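\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\AZ}{{\mathcal A}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Elliptic measure on arbitrary planar domains]{Elliptic measure with H\"older coefficients on arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the elliptic measure of any planar domain, for any real divergence form operator with H\"older coefficients, is concentrated on a set of $\sigma$-finite length. This follows from a more general fact: the Riesz measure of a subsolution in the plane does not charge its critical set. We also deduce that a nonzero complex measure cannot have an absolutely convergent Cauchy transform which vanishes almost everywhere with respect to the measure itself.
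\end{abstract}

\maketitle

\section{Introduction}

This paper is about the size of the sets which carry elliptic measure in the plane. We extend the theorems of Jones and Wolff on harmonic measure to all operators with H\"older coefficients, with no assumption on the domain. The main step is a lower bound for the gradient of a subsolution on the support of its own Riesz measure.

Our argument has some features in common with the method used by Reguera and Tolsa \cite{RT} to bound Riesz transforms from below, which in turn builds on work of Eiderman, Nazarov, Tolsa and Volberg \cite{ENV}, \cite{NTV}.

Let us fix the setting. Let $A(x)$, $x\in\R^2$, be a real $2\times2$ matrix, not necessarily symmetric, such that for some $\lambda>0$
$$A(x)\xi\cdot\xi\geq\lambda|\xi|^2,\qquad |A(x)|\leq\lambda^{-1}\qquad\mbox{for all }x,\xi\in\R^2.$$
We assume that $A$ is locally H\"older continuous with exponent $\alpha\in(0,1)$, and we put
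$$L=\dv(A\nabla\,\cdot\,).$$
The continuous weak solutions of $Lh=0$ are called $L$-harmonic. For a bounded domain $\Omega$, the elliptic measures $\omega^p_\Omega$, $p\in\Omega$, are those for which $p\mapsto\int f\,d\omega_\Omega^p$ is the Perron solution of the Dirichlet problem with continuous datum $f$. If $\Omega$ is unbounded, $\omega^p_\Omega$ is the increasing limit, as $R\to\infty$, of the restrictions of $\omega^p_{\Omega\cap B(0,R)}$ to $\partial\Omega\cap B(0,R)$. The main theorem is the following.

\begin{theorem}\label{teomain}
Let $L$ be as above, let $\Omega\subset\R^2$ be any domain, and let $p\in\Omega$. Then
\begin{equation}\label{eqdens}
\limsup_{r\to0}\frac{\omega^p_\Omega(B(x,r))}{r}>0\qquad\mbox{for $\omega^p_\Omega$-a.e.\ $x$.}
\end{equation}
Consequently, $\omega_\Omega^p$ is concentrated on a set of $\sigma$-finite $\HH^1$ measure, and its Hausdorff dimension is at most $1$.
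\end{theorem}

For the Laplacian, Makarov \cite{Mak} showed that harmonic measure has dimension $1$ in simply connected domains. Jones and Wolff \cite{JW} proved that the dimension is at most $1$ in all planar domains, and Wolff \cite{W1} obtained the $\sigma$-finiteness. These results fail in $\R^3$ \cite{W2}. They also fail in the plane for bounded measurable coefficients, by an example of Sweezy \cite{Sw}.

For regular coefficients, the closest result we know is due to Guill\'en-Mola, Prats and Tolsa \cite{GPT}. They proved the $\sigma$-finiteness when $A$ is Lipschitz and $\Omega$ is Reifenberg flat with small constant. Guill\'en-Mola \cite{Gu} has transferred the theorems on harmonic measure by means of quasiconformal maps, under restrictions either on the matrix (symmetric with determinant one) or on the connectivity of the domain. As far as we know, the case of a general matrix and a general domain was open even for Lipschitz coefficients, and even for the bound on the dimension.

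Theorem \ref{teomain} comes from a result in which there is no domain at all. An upper semicontinuous function $u:U\to[-\infty,\infty)$, finite on a dense subset of the open set $U$, is $L$-subharmonic if it satisfies the comparison principle with $L$-harmonic functions on the open sets compactly contained in $U$. Then $Lu$ is a positive Radon measure, the Riesz measure of $u$. We define the critical set of $u$ by
$$Z(u)=\Bigl\{x\in U:\ u(x)>-\infty,\ \ \limsup_{y\to x}\frac{u(y)-u(x)}{|y-x|}\leq0\Bigr\}.$$
It contains all the points where $u$ is differentiable with zero gradient.

\begin{theorem}\label{teocrit}
Let $u$ be $L$-subharmonic in an open set $U\subset\R^2$, with Riesz measure $\mu$. Then $\mu(Z(u))=0$.
\end{theorem}

For the Laplacian and the absolutely continuous part of $\mu$, a result of this type holds in all dimensions; see Ambrosio, Ponce and Rodiac \cite{APR}. The content of Theorem \ref{teocrit} lies in the singular part, for which it is false in $\R^3$ because of \cite{W2}. The theorem seems to be new for the Laplacian too, and in that case it gives a short proof of the result in \cite{W1}.

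There is a second consequence. For a finite complex measure $\mu$ in $\C$, write
$$\CC\mu(z)=\lim_{\ve\to0}\int_{|z-w|>\ve}\frac{d\mu(w)}{z-w},\qquad U^{\mu}(z)=\int\frac{d|\mu|(w)}{|z-w|}.$$
Tolsa and Verdera \cite{TV} asked whether, trivial cases apart, $\CC\mu=0$ $|\mu|$-a.e.\ forces $\mu=0$. They proved this for absolutely continuous measures, and for measures with linear growth and finite curvature. Point masses and the equilibrium measure of a segment show that something must be excluded. Further examples and uniqueness theorems are due to Melnikov, Poltoratski and Volberg \cite{MPV}.

\begin{coro}\label{corocauchy}
Let $\mu$ be a finite complex measure in $\C$.
\begin{itemize}
\item[(a)] The set where $U^\mu<\infty$ and $\CC\mu=0$ has zero $|\mu|$ measure.
\item[(b)] If $\mu\geq0$, the set of points $z$ with $\CC\mu(z)=0$ and $\mu(B(z,r))=o(r)$ has zero $\mu$ measure. So if $\CC\mu=0$ $\mu$-a.e., then $\mu$ is concentrated on a set of $\sigma$-finite length.
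\end{itemize}
\end{coro}

Thus the question has an affirmative answer whenever the Cauchy integral converges absolutely $|\mu|$-a.e. We do not prove (b) for complex measures, nor Theorem \ref{teomain} for coefficients which are only continuous.

Let us compare our argument with \cite[Section 7]{RT}. There the measure is replaced by an absolutely continuous one and by the solution of an extremal problem, and the maximum principle then prevents its Riesz transform from being small on the support. The estimate is made in $L^r$, and $r$ is lowered below $2$ so that the cubes of highest density do not dominate. We borrow the idea of lowering the exponent, but we have to go down to $r=0$, since the gradient is known to be small only on a part of the measure. In our argument the extremal object is the least Lipschitz majorant of $u$, which is still a subsolution by a touching point argument. The maximum principle enters through the sign of the total curvature of closed level curves.

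The integral of the logarithm of the gradient against harmonic measure goes back to Carleson \cite{Ca} and Jones and Wolff \cite{JW}. Curvature of level sets is also central in the recent work of Badger and Jain \cite{BJ} on harmonic measure in $\R^n$.

The plan of the paper is the following. Section 2 collects known facts and makes a change of variables. In Section 3 we study the Lipschitz majorant, and in Section 4 we regularize it. Section 5 contains the logarithmic lower bound. Theorem \ref{teocrit} and Corollary \ref{corocauchy} are proved in Section 6, and Theorem \ref{teomain} in Section 7.

\section{Preliminaries}

We write $B_r=B(0,r)$, and $a\lesssim b$ means $a\leq Cb$. We fix a smooth radial function $\vphi\geq0$, supported in $B_1$ and with integral $1$, and we set $\vphi_\delta(x)=\delta^{-2}\vphi(x/\delta)$. The vector $\xi^\perp$ is $\xi$ rotated by $\pi/2$, and $M:S=\sum_{i,j}M_{ij}S_{ij}$.

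\subsection{About subharmonic functions}

For the potential theory of $L$ see \cite{He} and \cite{HKM}, and for the Green function in the plane see \cite{CL}. An $L$-subharmonic function $u$ belongs to $W^{1,1}_{loc}$, and its Riesz measure $\mu$ satisfies $\int\psi\,d\mu=-\int A\nabla u\cdot\nabla\psi$ for $\psi\in C^1_c$.

Let $B=B(x,r)$, let $G_B$ be the Green function of $B$, and let $H_Bu$ be the solution of the Dirichlet problem in $B$ with datum $u$. We have
$$H_Bu(x)-u(x)=\int_BG_B(x,y)\,d\mu(y),\qquad
c\log\frac{r}{2|x-y|}\leq G_B(x,y)\leq C\log\frac{2r}{|x-y|}.$$
So, if we denote
$$n_\mu(x,r)=\int_0^r\mu(B(x,t))\,\frac{dt}t,$$
then for $u(x)>-\infty$ and $r$ small,
\begin{equation}\label{eqjensen}
c\,n_\mu(x,r/2)\leq H_{B(x,r)}u(x)-u(x)\leq C\,n_\mu(x,2r),
\end{equation}
with $c,C>0$ depending only on the ellipticity.

\subsection{A change of variables}

The use of solutions as coordinates is classical.

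\begin{lemma}\label{lemcoord}
To prove Theorem \ref{teocrit}, it suffices to show that $\mu(Z(u)\cap B_1)=0$ when $\overline{B_6}\subset U$, $A\in C^\alpha(\overline{B_6})$, and
\begin{equation}\label{eqdivfree}
\partial_1A_{1j}+\partial_2A_{2j}=0\quad\mbox{in $U$, for $j=1,2$.}
\end{equation}
\end{lemma}

\begin{proof}
Given $x_0\in U$ and a small $r$, let $h_j$ be $L$-harmonic in $B(x_0,r)$ with boundary values $x_j$. Then $L(h_j-x_j)=-\dv((A-A(x_0))e_j)$. By rescaling and the Schauder estimates \cite[Section 8.11]{GT}, $|\nabla h_j-e_j|\lesssim r^\alpha$. Hence $h=(h_1,h_2)$ is a $C^{1,\alpha}$ diffeomorphism near $x_0$.

The function $u\circ h^{-1}$ is subharmonic for the operator with matrix
$$\Bigl(\frac{Dh\,A\,Dh^T}{\det Dh}\Bigr)\circ h^{-1},$$
which is elliptic and of class $C^\alpha$. Its Riesz measure and its critical set are the images by $h$ of those of $u$. The new coordinate functions are solutions, and this is \eqref{eqdivfree}. We finish with a translation, a dilation, and a countable covering of $U$.
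\end{proof}

In the rest of this section and in Sections 3, 4 and 5 we assume that $A$ is as in the lemma. Then $L$ is also a non-divergence form operator:
$$L\psi=A:\nabla^2\psi\qquad\mbox{for }\psi\in C^2.$$
In particular, weak solutions of $Lw=f$ with $f$ smooth are of class $C^2$. Indeed, in any small disc the non-divergence Dirichlet problem with datum $w$ has a classical solution \cite[Theorem 6.13]{GT}, and it equals $w$ by the maximum principle.

\subsection{Test functions}

We say that $\psi$ touches $u$ from above at $x$ if $u\leq\psi$ near $x$ and $u(x)=\psi(x)$.

\begin{lemma}\label{lemtest}
If $u$ is $L$-subharmonic in $B_6$ and $\psi\in C^2$ touches $u$ from above at $x$, then $L\psi(x)\geq0$. Conversely, a continuous function with this property in an open subset of $B_6$ is $L$-subharmonic there.
\end{lemma}

\begin{proof}
If $L\psi(x)<0$, then $\psi_1=\psi+\ve(|\cdot-x|^2-r^2)$ satisfies $L\psi_1<0$ in $B=B(x,r)$ for small $\ve$ and $r$. Since $u\leq\psi_1$ on $\partial B$, we get $u\leq H_B\psi_1\leq\psi_1$ in $B$, which fails at $x$.

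For the converse, suppose that $h$ is $L$-harmonic in $D$, that $u\leq h$ on $\partial D$, and that $u>h$ somewhere in $D$. For small $\ve$, the function $u-h+\ve|\cdot|^2$ has an interior maximum. This is impossible because $L(h-\ve|\cdot|^2)<0$.
\end{proof}

\section{The Lipschitz majorant}

Here we remove the places where the gradient is large, while keeping a fixed part of the measure on the critical set.

\begin{lemma}\label{lemlip}
Let $u$ be $L$-subharmonic near $\overline{B_6}$, with Riesz measure $\mu$. Let $F\subset B_1$ be a compact set where $u$ is finite. Suppose that
\begin{equation}\label{equnif}
u(y)\leq u(x)+\eta(|y-x|)\,|y-x|\qquad\mbox{for }x\in F,\ y\in\overline{B_6},
\end{equation}
where $\eta\geq0$ is bounded, non-decreasing, and $\eta(0^+)=0$. Then there is a Lipschitz $L$-subharmonic function $v$ in $B_5$, with Riesz measure $\nu$, such that:
\begin{itemize}
\item[(a)] $\nu(F)\geq c_0\,\mu(F)$ for some $c_0>0$;
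\item[(b)] $\displaystyle\frac1{r^{3}}\int_{B(x,r)}|v-v(x)|\lesssim\eta(8r)$ for $x\in F$ and $0<r<1$.
\end{itemize}
\end{lemma}

For $\Lambda>0$ we set
$$v(x)=\max_{y\in\overline{B_6}}\bigl(u(y)-\Lambda|x-y|\bigr).$$
This is the least $\Lambda$-Lipschitz majorant of $u$. Take finitely many points $y_j\in B_6$, with $u(y_j)$ finite, such that each $x\in B_5$ is within distance $1/2$ of one of them. We fix
$$\Lambda>2\sup\eta,\qquad \Lambda>2\Bigl(\max_{\overline{B_6}}u-\min_ju(y_j)\Bigr).$$
By the second condition, for $x\in B_5$ the maximum is not attained on $\partial B_6$.

Since $L$ is not translation invariant, the usual argument for sup-convolutions does not apply. In the plane it can be replaced by the observation that $v$ is convex, in the sense of test functions, away from the contact set.

\begin{lemma}\label{lemtouch}
The function $v$ is $L$-subharmonic in $B_5$.
\end{lemma}

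\begin{proof}
Let $\psi\in C^2$ touch $v$ from above at $x\in B_5$, and let $y\in B_6$ be a point where the maximum defining $v(x)$ is attained. If $y=x$, then $\psi$ also touches $u$ from above at $x$, and so $L\psi(x)\geq0$.

Suppose that $y\neq x$. Let $e=(y-x)/|y-x|$, and let $\zeta$ be a unit vector which is not parallel to $e$. For small $h=s\zeta+te$, the definition of $v$ gives
$$u(y+h)\leq v(x+s\zeta)+\Lambda|y-x+te|\leq\psi(x+s\zeta)+\Lambda\bigl(|y-x|+t\bigr),$$
with equality for $h=0$. Write $s=\ell\cdot h$, where $\ell\neq0$. The right side is a $C^2$ function of $h$, and its Hessian at $0$ is $\partial^2_\zeta\psi(x)\,\ell\otimes\ell$. By Lemma \ref{lemtest},
$$\partial_\zeta^2\psi(x)\;A(y)\ell\cdot\ell\geq0.$$
Thus $\partial^2_\zeta\psi(x)\geq0$, and by continuity this holds for every $\zeta$. Hence $L\psi(x)\geq0$ again, and Lemma \ref{lemtest} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlip}]
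Let $x\in F$ and $z\in B_5$. If $|y-x|\geq2|z-x|$, then $|z-y|\geq|y-x|/2$, and \eqref{equnif} yields $u(y)-\Lambda|z-y|\leq u(x)$. For the other points $y$ we use \eqref{equnif} directly. We obtain
$$v(z)\leq u(x)+2\eta(2|z-x|)\,|z-x|.$$
In particular $v(x)=u(x)$. Moreover, $V=v(x)+8r\eta(8r)-v$ is a nonnegative weak supersolution in $B(x,4r)$, with $V(x)=8r\eta(8r)$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, its mean on $B(x,r)$ is at most $CV(x)$. This proves (b).

Part (a) is a weak form of a lemma of Grishin (see \cite{So}), and we prove it directly. Since $v\geq u$ and $v(x)=u(x)$, from \eqref{eqjensen} we get
$$n_\mu(x,r/2)\leq C_1\,n_\nu(x,2r)\qquad\mbox{for $x\in F$ and $r$ small.}$$
Put $c_0=4^{-3}/C_1$. If $\nu(B(x,t))\leq c_0\,\mu(B(x,t))$ for all small $t$, then
$$n_\mu(x,r/2)\leq4^{-3}\,n_\mu(x,2r)<\infty$$
for small $r$, and by iteration $\mu(B(x,r))=O(r^3)$. In the plane, this happens only on a $\mu$-null set. So $\limsup_{t\to0}\nu(B(x,t))/\mu(B(x,t))\geq c_0$ for $\mu$-a.e.\ $x\in F$, and (a) follows from the differentiation theorem \cite[Chapter 2]{Mat}.
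\end{proof}

\section{The approximating functions}

Mollification does not preserve subsolutions of $L$. However, for Lipschitz functions the error can be corrected at a small cost in $C^1$.

\begin{lemma}\label{lemsmooth}
Let $v$ be Lipschitz and $L$-subharmonic in $B_5$, with Riesz measure $\nu$. For $0<\delta<1/2$ there is $w_\delta\in C^2(B_4)$ such that
$$Lw_\delta=\nu*\vphi_\delta\qquad\mbox{and}\qquad
\|\nabla w_\delta-\nabla(v*\vphi_\delta)\|_{L^\infty(B_4)}\leq C(A,v)\,\delta^{\alpha/2}.$$
\end{lemma}

\begin{proof}
On $\overline{B_4}$ consider
$$E_\delta(x)=A\nabla(v*\vphi_\delta)(x)-(A\nabla v)*\vphi_\delta(x)
=\int\bigl(A(x)-A(y)\bigr)\nabla v(y)\,\vphi_\delta(x-y)\,dy.$$
Clearly $|E_\delta|\lesssim\delta^\alpha$. For $|x-x'|\leq\delta$ we have
$$|E_\delta(x)-E_\delta(x')|\lesssim|x-x'|^\alpha+\delta^{\alpha-1}|x-x'|\lesssim|x-x'|^\alpha.$$
Therefore $\|E_\delta\|_{C^{\alpha/2}}\lesssim\delta^{\alpha/2}$. Let $z_\delta\in W^{1,2}_0(B_4)$ solve $Lz_\delta=\dv E_\delta$. The Schauder estimates \cite[Section 8.11]{GT} give $\|\nabla z_\delta\|_\infty\lesssim\delta^{\alpha/2}$. The function $w_\delta=v*\vphi_\delta-z_\delta$ is a weak solution of $Lw_\delta=\nu*\vphi_\delta$, and so it is of class $C^2$.
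\end{proof}

\section{The logarithmic lower bound}

In this section we prove the main estimate of the paper.

\begin{lemma}\label{lemlog}
Let $K\geq1$ and let $w\in C^2(\overline{B_3})$ satisfy
$$Lw\geq0,\qquad|\nabla w|\leq K,\qquad\int_{B_3}Lw\leq K.$$
Then
$$\int_{B_1}\log\frac K{|\nabla w|}\;Lw\,dx\leq C(A,K).$$
\end{lemma}

Throughout the section $w$ is as in this lemma, and the implicit constants may depend on $A$ and $K$. Since $\nabla^2w=0$ a.e.\ on $\{\nabla w=0\}$, the integrals involving $\nabla^2w$ are taken over $\{\nabla w\neq0\}$. There we write $\tau=(\nabla w)^\perp/|\nabla w|$. We fix a smooth, radial, non-increasing function $\chi$, equal to $1$ on $B_1$ and supported in $B_{3/2}$.

We need two auxiliary results. The first is where the maximum principle and the dimension two are used.

\begin{lemma}\label{lemcurv}
We have $\displaystyle\int\chi\;\nabla^2w\,\tau\cdot\tau\,dx\geq-3\pi^2K$.
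\end{lemma}

\begin{proof}
The curvature of the level curves is $\kappa=\dv(\nabla w/|\nabla w|)=\nabla^2w\,\tau\cdot\tau/|\nabla w|$. For $r\leq3/2$, the coarea formula gives
$$\int_{B_r}\nabla^2w\,\tau\cdot\tau\,dx=\int_\R\int_{\{w=t\}\cap B_r}\kappa\,d\HH^1\,dt.$$
By Sard's theorem, almost every $t$ is a regular value of both $w$ and $w|_{\partial B_r}$. For such $t$, the set $\{w=t\}\cap\overline{B_r}$ consists of finitely many Jordan curves in $B_r$ and of $N(t)/2$ simple arcs with endpoints on $\partial B_r$, where $N(t)=\#(\{w=t\}\cap\partial B_r)$.

Inside each Jordan curve $w\leq t$, by the maximum principle. So $\nabla w$ points outwards, and the integral of $\kappa$ on the curve is $+2\pi$.

Each arc, together with an arc of $\partial B_r$, bounds a Jordan region. The circular arc turns by an angle in $(0,2\pi)$, and each of the two corners by an angle in $(0,\pi)$. As the total turning is $2\pi$, the integral of $\kappa$ on the arc is at most $2\pi$ in modulus. Consequently,
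$$\int_{B_r}\nabla^2w\,\tau\cdot\tau\,dx\geq-\pi\int_\R N(t)\,dt\geq-\pi\int_{\partial B_r}|\nabla w|\,d\HH^1\geq-2\pi^2rK.$$
It remains to write $\chi$ as an average of characteristic functions of the discs $B_r$.
\end{proof}

\begin{lemma}\label{lembesov}
For every $0<s<1$ and $|h|\leq1/2$,
$$\int_{B_2}|\nabla w(x+h)-\nabla w(x)|\,dx\leq C_s\,|h|^s.$$
\end{lemma}

\begin{proof}
We may assume that $w(0)=0$. Choose $1<q<2$ with $1-2/q'=s$. Put $r=|h|$, let $f$ be $Lw$ on $B_3$ and zero elsewhere, and let
$$k_r(x)=\frac{x}{2\pi|x|^2}\int_{|y|>|x|}\vphi_r(y)\,dy.$$
Then $f=f*\vphi_r+\dv(f*k_r)$, and from $\|f\|_1\leq K$ we get
$$\|f*\vphi_r\|_q\lesssim r^{s-1},\qquad\|f*k_r\|_q\lesssim r^s.$$
Let $z\in W^{1,2}_0(B_3)$ solve $Lz=\dv(f*k_r)$. By the $W^{1,q}$ estimate for divergence form operators with continuous coefficients \cite{AQ}, $\|z\|_{W^{1,q}(B_3)}\lesssim r^s$.

On the other hand, $L(w-z)=f*\vphi_r$ in $B_3$. So $w-z$ is of class $C^2$, and the interior $W^{2,q}$ estimate for non-divergence operators \cite[Theorem 9.11]{GT} gives $\|\nabla^2(w-z)\|_{L^q(B_{5/2})}\lesssim r^{s-1}$. Hence
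$$\|\nabla w(\cdot+h)-\nabla w\|_{L^q(B_2)}\lesssim r^s+|h|\,r^{s-1}=2|h|^s.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlog}]
Let $a(x)$ be the symmetric part of $A(x)$, multiplied by the positive number which makes $\det a=1$, and let $b=a^{1/2}$. Then $b\in C^\alpha$ and
$$g:=a:\nabla^2w\approx Lw\geq0.$$
For $\xi\neq0$, let $\theta(x,\xi)\in(-\pi/2,\pi/2)$ be the oriented angle from $\xi$ to $b(x)\xi$. For $0<\ve<1$ we define
$$\ell_\ve=\tfrac12\log\bigl(|b\xi|^2+\ve^2\bigr),\qquad
\Psi_\ve(x,\xi)=(\ell_\ve-1)\,a\xi+\theta\,\xi^\perp,\qquad\Psi_\ve(x,0)=0.$$
Given a vector field $P(x,\xi)$ and a symmetric matrix $S$, write
$$\DD P[S]=\sum_{i,j}\partial_{\xi_j}P_i\;S_{ij}.$$

Let us compute $\DD\Psi_\ve[S]$. Put $n=b\xi/|b\xi|$ and $S'=bSb$. Since $b$ is symmetric and $\det b=1$, we have $b(b\xi)^\perp=\xi^\perp$. Thus
$$\nabla_\xi\ell_\ve=\frac{a\xi}{|b\xi|^2+\ve^2},\qquad
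\nabla_\xi\theta=\frac{\xi^\perp}{|b\xi|^2}-\frac{\xi^\perp}{|\xi|^2}.$$
The derivative of $\xi\mapsto\xi^\perp$ is antisymmetric, so it does not contribute. We get
$$\DD\Psi_\ve[S]=(\ell_\ve-1)\,a:S+\frac{|b\xi|^2}{|b\xi|^2+\ve^2}\,S'n\cdot n+S'n^\perp\cdot n^\perp-\frac{S\xi^\perp\cdot\xi^\perp}{|\xi|^2}.$$
Now $S'n\cdot n+S'n^\perp\cdot n^\perp=\operatorname{tr}S'=a:S$. Taking $\xi=\nabla w(x)$ and $S=\nabla^2w(x)$, we arrive at
\begin{equation}\label{eqident}
\ell_\ve\,g=\DD\Psi_\ve[\nabla^2w]+\nabla^2w\,\tau\cdot\tau+\frac{\ve^2}{|b\nabla w|^2+\ve^2}\,S'n\cdot n.
\end{equation}

We claim that, uniformly in $\ve$,
\begin{equation}\label{eqclaim}
\Bigl|\int\chi(x)\,\DD\Psi_\ve(x,\nabla w)[\nabla^2w]\,dx\Bigr|\leq C(A,K).
\end{equation}
Granting this, we multiply \eqref{eqident} by $\chi$, integrate, and let $\ve\to0$. The last term disappears by dominated convergence, and on the left side we use monotone convergence. By \eqref{eqclaim} and Lemma \ref{lemcurv},
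$$\int\chi\,\log|b\nabla w|\;g\,dx\geq-C(A,K).$$
Since $0\leq\log(K/|\nabla w|)\leq C-\log|b\nabla w|$ and $\int\chi g\lesssim1$, the lemma follows.
\end{proof}

If $a$ is constant, \eqref{eqclaim} is just an integration by parts. For H\"older coefficients we use a telescoping argument of the kind which defines Young's integral \cite{Yo}.

\begin{proof}[\bf Proof of \eqref{eqclaim}]
Set $P(x,\xi)=\chi(x)\Psi_\ve(x,\xi)$ for $|\xi|\leq K$. The field $\Psi_\ve$ depends on $x$ only through $b$. Its first derivatives in $\xi$, and its mixed derivatives in $b$ and $\xi$, are bounded by $C(1+|\log|\xi||)$, uniformly in $\ve$. So $|P|\lesssim1$ and, for every $0<\gamma<1$,
\begin{equation}\label{eqrect}
|P(y,\xi)-P(z,\xi)-P(y,\xi')+P(z,\xi')|\leq C_\gamma\,|y-z|^\alpha|\xi-\xi'|^\gamma.
\end{equation}

For $k\geq4$ put $\rho_k=\vphi_{2^{-k}}$ and $P_k(\cdot,\xi)=\rho_k*\rho_k*P(\cdot,\xi)$, and consider
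$$T_k=\int\DD P_k(x,\nabla w)[\nabla^2w]\,dx.$$
For fixed $\ve$, the derivative $\nabla_\xi P$ is bounded, and it is continuous in $x$. Hence $T_k$ converges to the integral in \eqref{eqclaim}. The map $x\mapsto P_k(x,\nabla w(x))$ is Lipschitz and supported in $B_{7/4}$, so its divergence has integral zero. That is,
$$T_k=-\int(\dv_xP_k)(x,\nabla w(x))\,dx.$$
In particular $|T_4|\lesssim1$.

Since $\rho_{k+1}*\rho_{k+1}-\rho_k*\rho_k=(\rho_{k+1}-\rho_k)*(\rho_{k+1}+\rho_k)$, we have
$$T_k-T_{k+1}=\int_{B_{7/4}}\iint(\rho_{k+1}-\rho_k)(x-z)\;\nabla(\rho_{k+1}+\rho_k)(z-y)\cdot P(y,\nabla w(x))\,dx\,dy\,dz.$$
For each $z$, the first kernel has mean zero in $x$ and the second has mean zero in $y$. So we may replace $P(y,\nabla w(x))$ by the double difference in \eqref{eqrect}, with $\xi=\nabla w(x)$ and $\xi'=\nabla w(z)$. By H\"older's inequality and Lemma \ref{lembesov},
$$|T_k-T_{k+1}|\lesssim2^{k(1-\alpha)}\sup_{|h|\leq2^{-k}}\int_{B_2}|\nabla w(z+h)-\nabla w(z)|^\gamma\,dz\lesssim2^{k(1-\alpha-\gamma s)}.$$
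We choose $\gamma,s<1$ with $\gamma s>1-\alpha$ and sum over $k$.
\end{proof}

\section{The critical set and the Cauchy transform}

\begin{proof}[\bf Proof of Theorem \ref{teocrit}]
We make the reduction in Lemma \ref{lemcoord} and suppose that $\mu(Z(u)\cap B_1)>0$. On $Z(u)$, the Borel functions
$$x\mapsto\sup_{0<|y-x|<r}\frac{(u(y)-u(x))_+}{|y-x|}$$
decrease to $0$ as $r\to0$. By Egorov's theorem, there is a compact set $F\subset Z(u)\cap B_1$ with $\mu(F)>0$ on which the convergence is uniform and $u$ is bounded below. As $u$ is bounded above on $\overline{B_6}$, \eqref{equnif} holds for some $\eta$.

Let $v$ and $\nu$ be given by Lemma \ref{lemlip}, so that $\nu(F)>0$, and let $w_\delta$ be given by Lemma \ref{lemsmooth}. The functions $w_\delta$ satisfy the assumptions of Lemma \ref{lemlog} with $K$ independent of $\delta$.

Let $F_\delta$ be the $\delta$-neighborhood of $F$, which is contained in $B_1$ for small $\delta$. If $|y-x|<\delta$ with $x\in F$, then by Lemma \ref{lemlip} (b),
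$$|\nabla(v*\vphi_\delta)(y)|\lesssim\frac1{\delta^3}\int_{B(x,2\delta)}|v-v(x)|\lesssim\eta(16\delta).$$
So $|\nabla w_\delta|\leq m_\delta:=C(\eta(16\delta)+\delta^{\alpha/2})$ on $F_\delta$. Also $\int_{F_\delta}\nu*\vphi_\delta\geq\nu(F)$. For small $\delta$, Lemma \ref{lemlog} then gives
$$\nu(F)\,\log\frac K{m_\delta}\leq\int_{B_1}\log\frac K{|\nabla w_\delta|}\,Lw_\delta\,dx\leq C(A,K).$$
This is absurd, because $m_\delta\to0$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corocauchy} (b)]
The function
$$u(z)=\int\log\frac{|z-w|}{1+|w|}\,d\mu(w)$$
is subharmonic and $\Delta u=2\pi\mu$. Suppose that $\CC\mu(z)=0$ and $\mu(B(z,r))=o(r)$. Then $u(z)$ is finite. Using $\log|1+\zeta|\leq\operatorname{Re}\zeta+|\zeta|^2/2$, for $|h|=r$ we obtain
\begin{align*}
u(z+h)-u(z)&\leq\operatorname{Re}\int_{|z-w|>r}\frac{h\,d\mu(w)}{z-w}+\frac{r^2}2\int_{|z-w|>r}\frac{d\mu(w)}{|z-w|^2}\\
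&\quad+\int_{|z-w|\leq r}\log\frac{2r}{|z-w|}\,d\mu(w).
\end{align*}
The three terms are $o(r)$. Hence $z\in Z(u)$, and Theorem \ref{teocrit} applies. For the last assertion, recall that the set where a finite measure has positive upper linear density has $\sigma$-finite length \cite[Theorem 6.9]{Mat}.
\end{proof}

To pass from positive to complex measures we use the following combination of the lemmas of Forelli and Rainwater; see \cite[Section II.7]{Ga} and \cite[Chapter 9]{Ru}. Let $\AZ$ be a uniform algebra on a compact space $X$, and let $x_0\in X$. Suppose that a finite positive measure $\sigma$ is singular to every probability measure which represents evaluation at $x_0$. Then there are $f_n\in\AZ$ with
\begin{equation}\label{eqforelli}
\|f_n\|_\infty\leq1,\qquad f_n(x_0)\to1,\qquad f_n\to0\quad\sigma\mbox{-a.e.}
\end{equation}

\begin{proof}[\bf Proof of Corollary \ref{corocauchy} (a)]
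Suppose that the set in question has positive $|\mu|$ measure. By Egorov's theorem, it contains a compact set $F$ with $|\mu|(F)>0$ such that
$$\lim_{r\to0}\,\sup_{z\in F}\int_{B(z,r)}\frac{d|\mu|(w)}{|z-w|}=0.$$
We may assume that $d\mu/d|\mu|$ stays in a short arc on $F$. We also remove thin open strips around a dense countable family of horizontal and vertical lines of zero measure. Then $\mu(F)\neq0$ and $F$ is totally disconnected, so that its complement in the Riemann sphere $X$ is connected.

Let $\sigma$ be the restriction of $|\mu|$ to $F$. If $z'$ is a point of $F$ nearest to $z\in\C$, then $|z'-w|\leq2|z-w|$ for $w\in F$. Hence the integral $U^\sigma$ converges uniformly on $\C$, and it is bounded. So the space
$$\AZ_0=\{\CC(h\sigma):h\in L^\infty(\sigma)\}$$
consists of functions which are continuous on $X$, analytic off $F$, and zero at $\infty$. By partial fractions and Fubini,
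$$\CC(h_1\sigma)\,\CC(h_2\sigma)=\CC\bigl([h_1\,\CC(h_2\sigma)+h_2\,\CC(h_1\sigma)]\,\sigma\bigr).$$
Thus the uniform closure $\AZ$ of $\C+\AZ_0$ is an algebra. It separates the points of $X$, because $\sigma(F)>0$ and $\CC(w^{k+1}\sigma)(z)=z\,\CC(w^k\sigma)(z)-\int w^kd\sigma$.

Since $U^\mu$ is bounded on $F$, we have $\int\CC(h\sigma)\,d\mu=-\int h\,\CC\mu\,d\sigma=0$. Therefore
\begin{equation}\label{eqrepr}
\int f\,d\mu=f(\infty)\,\mu(\C)\qquad\mbox{for }f\in\AZ.
\end{equation}

Let $m$ be any probability measure on $X$ which represents evaluation at $\infty$, and let $m_0$ be its restriction to $\C$. Then $\int U^{m_0}d\sigma=\int U^\sigma dm_0<\infty$, and
$$\int h\,\CC m_0\,d\sigma=-\int\CC(h\sigma)\,dm=0\qquad\mbox{for all }h\in L^\infty(\sigma).$$
So $U^{m_0}(z)<\infty$ and $\CC m_0(z)=0$ for $\sigma$-a.e.\ $z$. At these points $m_0(B(z,r))=o(r)$, and by (b) they form an $m_0$-null set. Hence $m$ is singular to $\sigma$.

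We can now take $f_n$ as in \eqref{eqforelli}, with $x_0=\infty$. By Montel's theorem and the maximum principle, $f_n\to1$ on the connected set $X\setminus F$. Letting $n\to\infty$ in \eqref{eqrepr}, we get $\mu(\C\setminus F)=\mu(\C)$. This contradicts $\mu(F)\neq0$.
\end{proof}

\section{Proof of the main theorem}

By the definition of elliptic measure for unbounded domains, it is enough to prove \eqref{eqdens} when $\Omega$ is bounded. Write $\omega=\omega^p_\Omega$ and $L^*=\dv(A^T\nabla\,\cdot\,)$.

Let $u$ be the upper semicontinuous regularization of the Green function of $\Omega$ for $L^*$ with pole at $p$, extended by zero outside $\Omega$. We use the following classical facts (see \cite{He}, \cite{HKM}). The function $u$ is nonnegative and $L^*$-subharmonic in $\R^2\setminus\{p\}$, and its Riesz measure is $\omega$. It vanishes on $\partial\Omega$ outside a polar set, and $\omega$ does not charge polar sets. So $u=0$ $\omega$-a.e.

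Take $x\in\partial\Omega$ with $u(x)=0$ and $\omega(B(x,r))=o(r)$. Then $n_\omega(x,r)=o(r)$, and \eqref{eqjensen}, applied to $L^*$, gives $H_{B(x,r)}u(x)=o(r)$. The function $H_{B(x,r)}u$ is nonnegative and majorizes $u$. By Harnack's inequality,
$$\sup_{B(x,r/2)}u\lesssim H_{B(x,r)}u(x)=o(r).$$
That is, $x\in Z(u)$. Theorem \ref{teocrit}, for the operator $L^*$, tells us that these points form an $\omega$-null set. This proves \eqref{eqdens}.

Finally, for each $j\geq1$, the set where $\limsup_{r\to0}\omega(B(x,r))/r>1/j$ has finite $\HH^1$ measure \cite[Theorem 6.9]{Mat}. The union of these sets carries $\omega$, and Theorem \ref{teomain} follows. \qed

\end{document}
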